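\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\EMPH}[1]{\textbf{\emph{#1}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{An almost-linear time exact algorithm for\\ geometric transportation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in the plane with integer supplies summing to zero, the geometric transportation problem asks how to move the positive supply to the negative supply so that the total Euclidean distance traveled is minimum. We give a randomized algorithm that finds an \emph{exactly} optimal solution in $O(n^{1+\delta})$ time, for any constant $\delta>0$, provided the spread of the points and the total supply are polynomial in $n$. The coordinates may be arbitrary real numbers, and no general position is assumed.

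In particular, minimum cost Euclidean bipartite matching can be solved in almost-linear time for planar point sets of polynomial spread. The best published bound for these inputs was $O(n^2\polylog n)$, or $O(n^{3/2+\delta})$ when the points lie on an integer grid of polynomial size. Running times close to linear had been achieved only by approximation schemes.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in the plane, and let $\mu:P\to\mathbb Z\setminus\{0\}$ assign them \EMPH{supplies} that sum to zero. The points of positive supply form the set $P^+$ of \EMPH{sources}, and the rest form the set $P^-$ of \EMPH{sinks}. A \EMPH{transportation map} $\tau:P^+\times P^-\to\mathbb R_{\ge0}$ sends $\mu(a)$ units out of each source $a$ and $-\mu(b)$ units into each sink $b$. Its \EMPH{cost} is $\sum_{a,b}\tau(a,b)|ab|$, where $|ab|$ denotes Euclidean distance. The \EMPH{geometric transportation problem} asks for a map of minimum cost $\OPT$, a value also called the earth mover's distance. With supplies $\pm1$ it is the \EMPH{geometric bipartite matching problem}. The \EMPH{spread} of $P$ is its diameter divided by the distance of its closest pair.

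Exact algorithms for these problems have long been stuck at quadratic time. Vaidya~\cite{Vai89} solved the matching problem in $O(n^{5/2}\log n)$ time. Better data structures lowered the bound to $O(n^{2+\delta})$~\cite{AES99} and then $O(n^2\polylog n)$~\cite{KMR20}, and Agarwal et al.~\cite{AFP17} obtained the latter bound for general supplies. Sharathkumar~\cite{Sha13} matched points with integer coordinates at most $C$ in $O(n^{3/2+\delta}\log(nC))$ time. Gattani, Raghvendra, and Shirzadian~\cite{GRS23} achieved expected time roughly $n^{7/4}$ for random points of polynomial spread. See Park and Oh~\cite{PO26} for a recent discussion of the quadratic barrier.

Approximation has fared much better. Near-linear time $(1+\eps)$-approximation schemes are known for matching~\cite{RA20,ACRX22} and for transportation~\cite{KNP21,FL22}, culminating in the deterministic $O(n\eps^{-(d+2)}\log^5n\log\log n)$ time algorithm of Fox and Lu~\cite{FL23} for $d$ dimensions. The transportation algorithms solve a flow problem in a sparse spanner, and the spanner grows polynomially in $1/\eps$. Minimum cost flow in an explicit graph can now be solved exactly in almost-linear time~\cite{CKL22,BCK23,BCK24}, but these results do not apply directly. Our graph has $\Theta(n^2)$ edges, and its costs are real numbers whose sums can differ by arbitrarily little.

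\subsection{Our results}

We show that the approximation can be dispensed with. For any constant $\delta>0$, our algorithm computes an optimal transportation map in $O(n^{1+\delta})$ time with high probability, as long as the spread of $P$ and the total supply $U=\sum_p|\mu(p)|$ are $n^{O(1)}$. The map is integral, so for unit supplies it is a minimum cost perfect matching. Like the earlier exact algorithms, ours runs on a real RAM with square roots.

Two aspects of the result deserve mention.
\begin{itemize}
\item It covers both settings in which subquadratic algorithms had been published, points on a polynomial size grid~\cite{Sha13} and random points of polynomial spread~\cite{GRS23}. In both it brings the exponent arbitrarily close to $1$.
\item Bounded spread does not bound the precision of the input. Triples may be arbitrarily close to collinear, at as many different scales as there are points. The running time does not depend on these scales.
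\end{itemize}
Unlike the approximation scheme of~\cite{FL23}, our algorithm is randomized and confined to the plane, and it does not handle arbitrary spread or real supplies. We leave those cases open.

\subsection{Technical overview}

\subsubsection*{Dual ascent with real costs}

We multiply all costs by a growing parameter $t$ and maintain dual labels in which every optimal pair has polynomially bounded slack. An arc whose slack grows too large is useless and is deleted, in the spirit of Tardos's variable fixing~\cite{Tar85}. Between increases of $t$, we adjust the labels until sending $1/s$ units along each arc of slack $s$ nearly satisfies the supplies. This part uses the min-ratio cuts of van den Brand et al.~\cite{BCK24} and resembles the balancing algorithms of Li and Wice~\cite{Li26,LW26}.

We cannot afford a step for every doubling of $t$, because $t$ may cross an unbounded number of scales. Instead, we raise $t$ while moving the labels so that the slacks change almost as little as possible in a weighted $\ell_1$ norm. Such a move pays for itself in the same potential function that pays for the adjustments. The data structure that finds these moves works in any graph. (Hair, Li, Li, and Zhang~\cite{HLLZ26} recently handled real costs in almost-linear time for shortest paths, by different means.)

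\subsubsection*{Nearly collinear points}

The network in which all this happens has to stay sparse. Given feasible labels, a merge tree of lower envelopes represents the slacks of all pairs up to a factor of two using $n\polylog n$ arcs. Rebuilding it as $t$ grows carries us through any polynomial range of $t$. After that, pairs of small slack that cross are nearly collinear. Sharathkumar~\cite{Sha13} exploited this phenomenon on a grid, where it makes them exactly collinear. With real coordinates we are left with thin strips, each of which may still contain a quadratic number of relevant pairs.

We represent a strip by a path along a line that fits at least half of its points well. A point at distance $\eta$ from the line needs attention only while $t\eta^2$ is polynomially close to $1$. Afterwards it moves into thinner strips about half the size. The main difficulty is to connect a few such points to a long path without looking at the whole path. We attach them to coarse pieces of the path at underestimated costs and split a piece once it has caused too much error. Either the optimal dual solution breaks the path near the piece, which is rare, or the flow that caused the error was far from optimal, which earns enough potential to pay for the split.

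\subsection{Organization}

Section~\ref{sec:network} defines the network. Section~\ref{sec:flow} gives the dual ascent and bounds its length. Section~\ref{sec:recover} recovers a transportation map and states the main theorem. Section~\ref{sec:drift} builds the data structure for real costs in general graphs.

\section{Reduction to minimum cost flow in a sparse changing network}
\label{sec:network}

Fix $\delta>0$, assume $n$ is large, and let $m=\lceil n^{1+\delta}\rceil$. A \EMPH{pair} always consists of a source and a sink. We fix an integral optimal map and call the pairs it uses \EMPH{optimal}.

We scale $P$ to diameter $1$ and rotate it at random. With high probability, any two first coordinates then differ by at least $1/\Delta$ for a power of two $\Delta=n^{O(1)}$ with $\Delta\ge m,U$. We use the parameters $\sigma=\Delta^{-4}$, $\xi=2m\sigma$, and
\[
M_0=\Delta^3\ \ll\ \theta_0\ \ll\ \theta_1\ \ll\ W\ \ll\ 1/g\ \ll\ M_1\ \ll\ t_1\ \ll\ M_2 ,
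\]
where $X\ll Y$ means that $Y$ is a sufficiently large constant power of $X$. The exponent hidden in $\poly(\cdot)$ is an absolute constant.

Let $\exc(a,p,b)=|ap|+|pb|-|ab|$. If $\varphi$ is the angle between $p-a$ and $b-p$, then $\exc(a,p,b)=\Theta(\varphi^2\min\{|ap|,|pb|\})$. We will also use the following facts about points of $P$ within distance $w\le\Delta^{-3}$ of a line. Any two span a segment at angle $O(\Delta w)$ to the line. Their order along the line is their order by first coordinate or its reverse. Any three, taken in order, have excess $O(\Delta^2w^2)$.

\subsection{Labels and slack}

We maintain a \EMPH{time} $t$, initially $1/U$, and a directed acyclic \EMPH{network}. Its nodes are the points of $P$, some additional points of the plane, and abstract \EMPH{Steiner nodes}. Sources have no incoming arcs and sinks have no outgoing arcs. Each node $v$ has a \EMPH{label} $y_v$, initially $0$ on $P$. An arc $e=(u,v)$ has a cost $c_e$, an offset $o_e$, and a \EMPH{slack}
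\[ s_e=tc_e+y_u-y_v+o_e . \]
An arc is \EMPH{straight} if it joins two points of the plane, its cost is its length, and it was created with offset $0$. For any two labeled points of the plane, let $S(p,q)=t|pq|+y_p-y_q$. Summing $S$ over the optimal pairs, weighted by their flow, gives
\[ \gap=t\cdot\OPT+\sum_{p\in P}\mu(p)y_p . \]

Section~\ref{sec:flow} explains how $t$ and $y$ evolve. For now we need only the following facts. Time never decreases, and slacks stay positive. An arc is \EMPH{inspected} when it is created and before its slack changes by a factor of two. Inspection deletes the arc if its slack exceeds its \EMPH{limit}, which is $M_2$ unless stated otherwise. If the slack is below $\sigma$, inspection \EMPH{pads} the offset to raise it to $\sigma$. There are at most $m$ inspections, so all padding totals at most $m\sigma$. Every other change to the network is made at a \EMPH{centered} moment, when all slacks are at least $1/(4U)$.

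The run is divided into \EMPH{periods}, and part of the network is rebuilt at the start of each. We write $t_0$ and $y^0$ for the time and labels at the start of the current period.

\subsection{Envelope trees}

\begin{lemma}\label{lem:envelope}
Let $A$ be a set of $k$ labeled points, none on the line $\ell$. For $z\in\ell$, let $h_a(z)=y_a+t|az|$ and $L(z)=\min_{a\in A}h_a(z)$. In $k\polylog n$ time we can partition $\ell$ into $O(k\log^2n)$ intervals, called \EMPH{hubs}, and build an acyclic graph on $A$, the hubs, and other Steiner nodes, with arc weights in $[\sigma,M_2)$ and the following properties. Every path from a point $a$ to a hub $J$ has $O(\log n)$ arcs, and its total weight $\omega$ satisfies
\[ \omega-O(\sigma\log n)\ \le\ h_a(z)-L(z)\ \le\ 2\omega\qquad\text{for all }z\in J . \]
Such a path exists whenever $h_a(z)-L(z)<M_2$ for some $z\in J$.
\end{lemma}
\begin{proof}
Build a balanced binary tree on $A$, and let $L_v$ be the lower envelope of the functions below tree node $v$. Barring degeneracy, a difference $h_a-h_{a'}$ takes each value at most twice, and it always has $O(1)$ monotone parts. So the envelopes have linear complexity and can be merged in linear time~\cite{SA95}.

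Each tree node gets a partition of $\ell$. A leaf has a single interval, entered from its point by an arc of weight $\sigma$. An internal node $v$ takes the common refinement of its children's partitions. It also cuts wherever $L_{v'}-L_v$ crosses one of $\sigma,2\sigma,4\sigma,\dots,M_2$ for a child $v'$. This adds $O(\log n)$ cuts per point below $v$. Each interval $J$ of $v$ receives an arc from the interval of each child $v'$ that contains $J$. Its weight is the largest listed value that bounds $L_{v'}-L_v$ from below on $J$, or $\sigma$ if there is none. We omit arcs of weight $M_2$. The hubs are the intervals of the root. The claims hold because $h_a-L$ is the sum of the nonnegative differences $L_{v'}-L_v$ along the path from $a$ to the root.
\end{proof}

We call this graph an \EMPH{envelope tree}. Negating labels and reversing arcs gives an envelope tree for sinks, with $\bar h_b(z)=y_b-t|zb|$ and $\bar L=\max_b\bar h_b$.

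Let $Q\subseteq P$ be a set whose pairs all have $S\ge0$. The \EMPH{pair gadget} for $Q$ is built as follows. Halve $Q$ by a vertical line $\ell$ midway between two consecutive points. Build envelope trees on $\ell$ for the sources on the left and the sinks on the right. Observe that
\[ h_a(z)-\bar h_b(z)=S(a,b)+t\exc(a,z,b)\ge0 . \]
For each interval $K$ in the overlay of the two sets of hubs, join the two hubs containing $K$ by a \EMPH{connector} arc. Its weight is $\max\{\sigma,(L-\bar L)(z_K)\}$, where $z_K$ minimizes $L-\bar L$ on $K$. We omit it if that weight is at least $M_2$. Do the same with left and right exchanged, and recurse on both halves.

\begin{lemma}\label{lem:pair}
The pair gadget can be built in $|Q|\polylog n$ time. Every pair with $S(a,b)<M_2$ is joined by a path of weight at most $S(a,b)+O(\sigma\log n)$. A path of weight $\omega$ from $a$ to $b$ through connector $K$ satisfies $S(a,b)+t\exc(a,z_K,b)\le2\omega$.
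\end{lemma}
\begin{proof}
Write $h_a-\bar h_b=(h_a-L)+(L-\bar L)+(\bar L-\bar h_b)$ and apply Lemma~\ref{lem:envelope}. For the first bound, evaluate where $ab$ crosses $\ell$. For the second, evaluate at $z_K$.
\end{proof}

To \EMPH{install} an envelope tree or pair gadget at the start of a period, we give its Steiner nodes label $0$. An arc $e=(u,v)$ of weight $\omega_e$ gets offset $\omega_e$ and cost $(y^0_v-y^0_u)/t_0$, so its slack starts at $\omega_e$. We call these arcs \EMPH{weighted}. Steiner nodes that lie on no path between points of the plane are discarded.

\subsection{Tracks}

At first all pairs are \EMPH{covered} by the \EMPH{root}, for which we install the pair gadget of $P$ in every period. Once a period starts with $t\ge t_1$, the root is replaced by \EMPH{direct arcs}, which are straight arcs from a source to a sink, and by tracks.

A \EMPH{track} has a directed line $\ell$, which we identify with $\mathbb R$, and a set of \EMPH{members} from $P$. A point may belong to several tracks. The \EMPH{height} $\eta_p$ of a member is its distance from $\ell$. We will always have $t\eta_p^2\le2W$, and hence $\eta_p\le g$.

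Each member gets a \EMPH{station} on $\ell$. It lies $g$ after the member's projection for a source and $g$ before it for a sink. Stations appear in the same order as members, at least $1/(4\Delta)$ from each other and from the other members' projections. Consecutive stations are joined by forward straight arcs called \EMPH{rails}. A straight arc called a \EMPH{ramp} leads from each source to its station, and from each sink's station to the sink. Rails and ramps have limit $M_1$. A point stops being a member when its ramp is deleted.

A \EMPH{section} is a maximal run of stations connected by surviving rails, together with their members. A pair is \EMPH{covered} by the track if it lies in one section with the source first. Its \EMPH{route} along ramps and rails has length at most
\begin{equation}\label{eq:route}
|ab|+(\eta_a^2+\eta_b^2)/(2g).
\end{equation}

A member becomes \EMPH{active} when a period starts with $t\eta_p^2\ge1/(2M_1)$, and it is \EMPH{quiet} until then. It \EMPH{retires} when a period starts with $t\eta_p^2\ge W$. We regard the root as one section whose members are all active and all retire together.

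A period with any active member ends at time $(1+\rho)t_0$, where $\rho=n^{-o(1)}$ is fixed in Section~\ref{sec:flow}. Any other period is \EMPH{idle}. It ends when some member reaches $t\eta_p^2=1/(2M_1)$, and it is the last period if none ever will. Thus quiet members have $t\eta_p^2\le1/M_1$, and a member is active for at most $\Pi=O(\rho^{-1}\log n)$ periods.

By~\eqref{eq:route}, the route of a pair of quiet members is too long by at most $\sigma/t$. For pairs of active members, we install a pair gadget on the active members of each section in each period. It remains to connect active sources to quiet sinks. Quiet sources are connected to active sinks symmetrically. If an active source $a$ precedes a quiet sink $b$ with station $z$, then
\begin{equation}\label{eq:mixed}
t\exc(a,z,b)=O\bigl(t(g\Delta^2\eta_a^2+\Delta\eta_a\eta_b+\eta_b^2/g)\bigr)\le\sigma .
\end{equation}
The three terms come from moving $z$ to the projection of $b$, moving $b$ to that projection, and the ramp. So it suffices to connect active sources to the stations ahead of them.

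\subsection{Entering a track}

When sources of a track become active, we sort them into $O(\log n)$ classes, each with heights in some range $[\eta,2\eta]$. For each class and each dyadic interval $[u,u+d)$ of $\ell$ with $1/(16\Delta)\le d\le1$, the sources of the class that project into the interval form a \EMPH{group}, if there are any. The group's \EMPH{window} consists of the stations in $[u+2d,u+5d]$. Each source is in $O(\log n)$ groups, and their windows contain all stations beyond its own. Let $f_a(z)=|az|-z$ and $\lambda=2\eta^2/d^2$. Throughout $[u+2d,u+5d]$, every source $a$ of the group satisfies
\begin{equation}\label{eq:slope}
\lambda/150\le-f_a'\le\lambda .
\end{equation}

A group keeps its window partitioned into \EMPH{pieces}, which are runs of consecutive stations. We write a piece as $I=[z',z'']$ using its first and last stations. Initially the window is a single piece, except that in a newly created track every station is its own piece. The \EMPH{entry slack} of $a$ at $I$ is $S(a,I)=t(|az''|-(z''-z'))+y_a-y_{z'}$. For every station $z$ of $I$,
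\begin{equation}\label{eq:entry}
S(a,I)+S(z',z)+t\bigl(f_a(z)-f_a(z'')\bigr)=S(a,z).
\end{equation}
If the rails inside $I$ have $S\ge0$, then passing to a subpiece cannot decrease the entry slack.

At the start of a period, we truncate each window to the section containing its first station and drop from the group all sources that are not members of that section. We install an envelope tree on $\ell$ for the group and cut the pieces at the hub boundaries. Each piece $I=[z',z'']$ then gets an \EMPH{entry arc} from its hub to $z'$. The arc has offset $0$ and cost $L(z'')/t_0-(z''-z')$, where $L$ is the envelope at time $t_0$. Its initial slack is $\min_aS(a,I)$.

During a period, a piece may be \EMPH{split} at its midpoint. We then replace its entry arc with entry arcs for the two new pieces, from the same hub. The second piece is discarded if a rail separating it from $z'$ has been deleted. Because $L(z)/t_0-z$ is nonincreasing, the new arcs have at least the unpadded slack of the old one whenever the rails have $S\ge0$.

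\subsection{Creating tracks}\label{sec:create}

Each optimal pair is \EMPH{assigned} to the root, a direct arc, or a track. The assignment exists only in the analysis. Each membership is either \EMPH{open} or \EMPH{blocked}, and members of the root are open. We maintain that a blocked member $p$ has $t\exc(a,p,b)>\theta_1/2$ for every optimal pair $(a,b)$ assigned to its track with $p\ne a,b$.

Suppose a period starts and some section has a retiring member. Lemma~\ref{lem:invariants} will show that at this moment:
\begin{quote}
$(\ast)$ All pairs, rails, ramps, and entry slacks within the section have $S\ge0$, and all optimal pairs have $S\le M_0$.
\end{quote}
Let $Q$ consist of the section's active members, its quiet sinks whose station is last in a piece of a group of sources, and the symmetric quiet sources.

\begin{lemma}\label{lem:portal}
If a member $p$ of the section has $t\eta_p^2\ge\theta_1$, then every assigned optimal pair containing $p$ lies in $Q$.
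\end{lemma}
\begin{proof}
Say $p$ is a source and its partner $b$ is quiet, with station $z$ in a piece $[z',z'']$ of one of $p$'s groups. If $z\ne z''$, then \eqref{eq:mixed}, \eqref{eq:slope}, and~\eqref{eq:entry} give $S(p,b)\ge t(f_p(z)-f_p(z''))-\sigma\ge\theta_1/\poly(\Delta)-\sigma>M_0$.
\end{proof}

We build the pair gadget for $Q$, without installing it, and keep its arcs of weight at most $2M_0$. A pair is \EMPH{tight} if a path still joins it. By Lemma~\ref{lem:pair}, optimal pairs in $Q$ are tight, and tight pairs have $S\le\poly(M_0)$. For $p\in Q$, let
\[ \iota(p)=\min_aS(a,p)+\min_bS(p,b)=\min_{a,b}\bigl(S(a,b)+t\exc(a,p,b)\bigr), \]
where $a$ and $b$ range over the sources and sinks of $Q\setminus\{p\}$. For $i=0,1$, let $H_i$ be the set of open members $p\in Q$ with $\iota(p)\le\theta_i$. These sets have two properties.
\begin{itemize}
\item[(H1)] If $p\in Q\setminus H_i$, then every assigned optimal pair $(a,b)$ in $Q\setminus\{p\}$ has $t\exc(a,p,b)>\theta_i/2$.
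\item[(H2)] If $p\in H_i$, then all pairs of the section that contain $p$ and have $S\le\poly(M_0)$ point in the same direction up to an angle $\poly(\theta_i)/\sqrt t$.
\end{itemize}
The first follows from the definitions. For the second, say $p$ is a source and $a,b$ attain $\iota(p)$. Since $S(p,b)\ge0$, we have $S(a,p)\le\theta_i$. Any sink $b'$ of the section satisfies $0\le S(a,b')=S(a,p)+S(p,b')-t\exc(a,p,b')$. So if $S(p,b')\le\poly(M_0)$, then $b'-p$ is nearly parallel to $p-a$.

We now take four steps. Nearness is measured in the first coordinate.
\begin{enumerate}
\item For each connector, take the source outside $H_0$ nearest to $z_K$ among those that reach it. Likewise take the nearest sink outside $H_0$ that it reaches. If both exist, add a direct arc between them.
\item Find the \EMPH{clusters}, the connected components of the graph of tight pairs on $H_1$. For each point of $H_0$, attach to its cluster its nearest tight partner outside $H_1$, if there is one. A cluster together with its attachments is a \EMPH{bundle}.
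\item Make a new track of every bundle that contains a retiring member. Cluster points are open in it, and attachments are blocked. If the bundle has at most three points, add direct arcs for all its pairs instead.
\item Remove from the old track the retiring members and the cluster points of the bundles in step~3.
\end{enumerate}

These steps take $|Q|\polylog n$ time. We compute $\iota$ from additively weighted Voronoi diagrams~\cite{For87} of the $O(\log n)$ subsets obtained by fixing one bit of a point's index. Nearest partners come from dynamic programming in the gadget. The clusters are the components of the part of the gadget lying on paths between points of $H_1$.

By (H2), each bundle lies within $\poly(\theta_1)/\sqrt t$ of a directed line, and the tight pairs touching its cluster point forward along that line. For a new track with $k$ members, define the \EMPH{fit} of a line as the $(\lfloor k/2\rfloor+1)$st smallest distance from a member to it. We try $O(\log n)$ lines through two random members and keep the one of smallest fit. With high probability, some trial picks two of the members that realize the best possible fit, so our fit is within a factor $O(\Delta)$ of the best. All members start with $t\eta_p^2\le\poly(\theta_1)<W$. We label each station $z$ with $\min_ah_a(z)$, taken over the member sources. (A bundle with at least two points contains a source.) By $(\ast)$, all rails, ramps, and entry slacks of the new track have $S\ge0$.

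\begin{lemma}\label{lem:reassign}
The optimal pairs can be reassigned so that none of those left in the old track contains a removed point. Each reassigned pair has a direct arc or is a forward pair of a new track. The property of blocked members is preserved.
\end{lemma}
\begin{proof}
Let $(a,b)$ be an assigned optimal pair in $Q$. We claim that it has a direct arc, or else lies in a bundle with an endpoint in the cluster. If $a,b\in H_1$, they share a cluster. Suppose $a\in H_0$ and $b\notin H_1$. If $a$ had a nearer tight partner $b'\notin H_1$, then (H2) would give $t\exc(a,b',b)\le\poly(\theta_0)$, contradicting (H1). So $b$ is attached. The case $b\in H_0$, $a\notin H_1$ is symmetric.

Otherwise $a,b\notin H_0$. Let $K$ be the connector on their path. By Lemma~\ref{lem:pair}, every source $a'$ reaching $K$ has $t\exc(a',z_K,b)\le\poly(M_0)$. If such an $a'\notin H_0$ were nearer than $a$, then $t\exc(a,a',b)\le\poly(M_0)$, again contradicting (H1). The same holds for $b$, so step~1 adds the arc $(a,b)$.

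We reassign the pair to its direct arc, or to its bundle if that bundle is used in step~3. The latter happens whenever the pair contains a removed point and has no direct arc. Attachments may be blocked because of (H1).

It remains to show that a removed point $p$ is in no assigned optimal pair with a point $q\notin Q$. Otherwise, Lemma~\ref{lem:portal} implies that $p$ and the quiet point $q$ are both within $\sqrt{\theta_1/t}$ of $\ell$. So $p$ is not retiring and must be a cluster point. By (H2), its whole bundle is within $\poly(\theta_1)/\sqrt t$ of $\ell$. But that bundle contains a member of height at least $\sqrt{W/t}$.
\end{proof}

\begin{lemma}\label{lem:members}
With high probability, all tracks together have $O(n\log n)$ members at their creation.
\end{lemma}
\begin{proof}
Suppose a track created with $k$ members produces a bundle in step~3 with more than $k/2+1$ points. Some line then has fit $\poly(\theta_1)/\sqrt t$, and therefore so does $\ell$. At least two points of the bundle are that close to $\ell$, so the whole bundle is within $\poly(\theta_1)/\sqrt t$ of $\ell$. This is impossible, as it contains a retiring member. Hence a new track has at most $k/2+1\le3k/4$ members.

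A point is open in a new track only if it was open in the old one, from which it is then removed. So each point is open in $O(\log n)$ tracks. Finally, at least half the members of a new track are open.
\end{proof}

\subsection{Properties of the network}

To summarize, we do the following at the start of a period. We process every section with a retiring member, activate members and form their groups, and replace all pair gadgets, envelope trees, and entry arcs. The time taken is $n^{o(1)}$ per active member and per piece, plus $n^{o(1)}$ per member of each new track.

\begin{lemma}\label{lem:invariants}
As long as $\gap\le M_0-1$, all arcs are created with nonnegative slack, $(\ast)$ holds at the start of every period, and the following hold at all times.
\begin{itemize}
\item[(A)] Each optimal pair is covered by the root or track it is assigned to, or its assigned direct arc is present.
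\item[(B)] Each covered pair is joined by a path of total slack at most $S(a,b)+\xi$. If a source $a$ of a group is in the same section as the first station $z'$ of one of its pieces $I$, then a path from $a$ to $z'$ has total slack at most $S(a,I)+\xi$. The same holds for groups of sinks.
\end{itemize}
In particular, $\gap\ge-1$.
\end{lemma}
\begin{proof}
We use induction on the events of the run. While (A) and (B) hold, covered and optimal pairs have $S\ge-\xi$. So $\gap\ge-1$, and optimal pairs have $S\le\gap+1\le M_0$. At a centered moment, the covered pairs, rails, ramps, and entry slacks have $S\ge1/(4U)-\xi>0$. If a sink $b$ precedes a source $a$ in one section, the ramps and rails give $S(a,b)\ge t/\Delta-4tg-2nM_1-2\xi>0$. This proves $(\ast)$.

Subpieces inherit nonnegative entry slack. A source that was quiet until now has $S(a,I)\ge1/(4U)-O(\xi)$ for its initial piece, since its height is negligible. New tracks were discussed above. So everything is built from nonnegative values.

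For (B), quiet pairs use their routes. A path of weight $\omega$ in a pair gadget has, up to padding, total slack
\[ S(a,b)+\omega-(t/t_0)S^0(a,b), \]
where $S^0$ is the value at time $t_0$. Similarly, the path from $a$ through the entry arc of $I$ has total slack $S(a,I)+\omega-(t/t_0)(h_a-L)(z'')$, with $h_a$ and $L$ taken at time $t_0$. Lemmas~\ref{lem:envelope} and~\ref{lem:pair} give the required bounds. An active source reaches a quiet sink through an entry arc, rails, and a ramp, and \eqref{eq:mixed} and~\eqref{eq:entry} bound the slack of this path.

We must check that these paths are neither omitted nor deleted. Within a section, the rails and ramps bound every relevant value of $S$ by $O(nM_1)$, far below $M_2$. In the root, let $b'$ and $a'$ be optimal partners of $a$ and $b$. Then $S(a,b)+S(a',b')\le2M_0+2t$, so $S(a,b)\le5t_1$. As slacks are positive, no arc on these paths approaches $M_2$.

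Finally, by~\eqref{eq:route}, the route of an optimal pair has total slack at most $M_0+O(W/g)<M_1$. So its rails and ramps survive, as does an assigned direct arc. Together with Lemma~\ref{lem:reassign}, this proves (A).
\end{proof}

Some of our arcs are too cheap. We measure by how much using an \EMPH{error}
\[ \err_e=2\omega_e/t_0\ \text{ for weighted arcs},\qquad \err_e=\lambda(z''-z')\ \text{ for entry arcs}, \]
and $\err_e=0$ for straight arcs. Consider a path between two points of the plane whose inner nodes are Steiner nodes. By Lemmas~\ref{lem:envelope} and~\ref{lem:pair} and by~\eqref{eq:slope}, its length under $c+\err$ is at least the distance between its ends.

By linear programming duality, there is a $1$-Lipschitz function $\psi$ on the plane with $\sum_p\mu(p)\psi(p)=-\OPT$. We fix one. In each period we extend it to a Steiner node $v$ as the minimum of $\psi(a)$ plus the $(c+\err)$-length of a path from a source $a$ to $v$ in the installed gadget. For groups of sinks we use the symmetric rule. Every arc $e=(u,v)$ then has
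\[ c^*_e:=c_e+\err_e+\psi(u)-\psi(v)\ \ge\ 0 . \]
For a rail, $c_e^*$ is the same in all periods.

\section{Dual ascent for minimum cost flow}
\label{sec:flow}

For a function $\phi$ on nodes, let $(\nabla\phi)_{(u,v)}=\phi_u-\phi_v$. For a function $x$ on arcs, let $Ax$ be the net outflow at each node, so that $\langle x,\nabla\phi\rangle=\langle Ax,\phi\rangle$. We extend $\mu$ by zero to all nodes. Given positive weights $w$, let $\|D\|_w=\sum_ew_e|D_e|$ and
\[ \opt_w=\min_\phi\|c+\nabla\phi\|_w . \]
All weights lie in $[n^{-O(1)},n^{O(1)}]$. We use $\gamma=n^{o(1)}$ as a common bound on the overheads in Theorems~\ref{thm:cut} and~\ref{thm:tree} and Lemmas~\ref{lem:forest} and~\ref{lem:represent}.

\subsection{Two data structures}

\begin{theorem}[{\cite[Definition 5.2 and Theorem 5.4]{BCK24}}]\label{thm:cut}
A deterministic \EMPH{cut structure} maintains node potentials $y$ in a weighted graph. It supports edge insertions and deletions, potential queries, and updates to two entries of a node vector $q$ that sums to zero. At any time it offers a multiple $\phi$ of the indicator of a cut, with $\|\nabla\phi\|_w\le1$, and reports the value
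\[ \langle q,\phi\rangle\ge\gamma^{-1}\max_{\phi'}\langle q,\phi'\rangle/\|\nabla\phi'\|_w . \]
On request, it adds $\phi$ to $y$. It then returns a set containing each edge $e$ for which $w_e(\nabla y)_e$ has changed by at least $1$ since $e$ was inserted or last returned. Operations take $n^{o(1)}$ amortized time, and requests return at most $\gamma$ edges on average.
\end{theorem}

A \EMPH{drift structure} of capacity $N$ stores a graph on $N$ nodes whose arcs have weights and arbitrary real costs. At most $N$ arcs are ever inserted, counting initial arcs, and arcs may be deleted. It maintains a clock $t$ and potentials $y$ that can be queried. The \EMPH{drift} of an arc is $p_e=tc_e+(\nabla y)_e$.

It also supports up to $N$ \EMPH{steps}. Given a cap $\bar\alpha$, a step chooses $\alpha\in[0,\bar\alpha]$ and $\phi$ with $\|\alpha c+\nabla\phi\|_w\le1$, then adds $\alpha$ to $t$ and $\phi$ to $y$. The step is \EMPH{capped} if $\alpha=\bar\alpha$. If $\bar\alpha=\infty$ and $\opt_w=0$, the structure may \EMPH{halt} instead.

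After each step it reports some arcs. Let $\hat p_e$ be the drift of $e$ when it was inserted or last reported, and let $\beta\le1$ be a parameter. Only arcs with $w_e|p_e-\hat p_e|\ge\beta/2$ are reported, and afterwards all arcs have $w_e|p_e-\hat p_e|\le\beta$. So there are at most $2/\beta$ reports per step on average. We prove the next theorem in Section~\ref{sec:drift}.

\begin{theorem}\label{thm:drift}
There is a value $\Gamma=n^{o(1)}$ with the following property. For all $\beta,\nu\ge n^{-o(1)}$ and $N\le m$, there is a drift structure of capacity $N$ with total time $Nm^{2\delta}n^{o(1)}$, plus $n^{o(1)}$ per query. With high probability, at every moment the number of uncapped steps so far is at most
\[ \Gamma\sum_{\text{steps}}\alpha\cdot\opt_w+\nu N . \]
\end{theorem}

\subsection{The algorithm}

Let $\eps=1/(84\gamma\Gamma)$, $\kappa=16\gamma\eps$, and $\nu=\eps^2/(\gamma\log^2n)$. Let $\rho$ be a sufficiently small constant multiple of $\eps^2/\gamma$.

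Each arc stores $x_e=1/s_e$, computed at its latest inspection. We keep the network in a cut structure with $q=Ax-\mu$ and in a drift structure with capacity $m$ and $\beta=1$. Both use the weights $w=x/\eps$. A node's label is its initial label plus the changes of its potentials in the two structures. When either structure reports an arc, we inspect it, remove it from both, and reinsert it if it survives. Hence $|x_es_e-1|\le3\eps$ at all times, even partway through a step. By Lemma~\ref{lem:invariants}, the supplies can be routed in the network, so $q$ sums to zero on each component.

Each entry arc accumulates a \EMPH{charge} at rate $x_e\err_e$ per unit of time. We repeatedly perform the first applicable action below.
\begin{enumerate}
\item If the cut structure offers $\phi$ with $\langle q,\phi\rangle\ge16\eps^2$, add $\phi$ to the labels. This is a \EMPH{cut step}.
\item If an entry arc has charge $1$, split its piece.
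\item If $t$ has reached the end of the period, start a new one.
\item Take a \EMPH{drift step}, capped by the end of the period and by the next time a charge would reach $1$. Stop if the drift structure halts.
\end{enumerate}
The caps are kept in a priority queue. We call a moment \EMPH{centered} if action~1 does not apply. At such a moment,
\begin{equation}\label{eq:centered}
|\langle Ax-\mu,\phi\rangle|\le\kappa\|\nabla\phi\|_x\qquad\text{for all }\phi .
\end{equation}
Applying \eqref{eq:centered} to the indicators of prefixes of a topological order gives $x_e\le2U$. So $s_e\ge1/(4U)$, as promised.

A move by $(\alpha,\phi)$ changes the slacks by $D=\alpha c+\nabla\phi$ and changes the gap by $\alpha\OPT+\langle\mu,\phi\rangle$. Its \EMPH{benefit} is $\langle x,D\rangle$ minus the change in the gap. A cut step has benefit at least $16\eps^2$.

\begin{lemma}\label{lem:key}
At a centered moment, any $\alpha\ge0$ and $\phi$, with $D=\alpha c+\nabla\phi$, satisfy
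\[ \langle x,D\rangle-\bigl(\alpha\OPT+\langle\mu,\phi\rangle\bigr)\ \ge\ \tfrac12\alpha\langle x,c^*\rangle-2\alpha\langle x,\err\rangle-\kappa\|D\|_x . \]
\end{lemma}
\begin{proof}
Let $\phi'=\phi-\alpha\psi$. Then $D=\alpha(c^*-\err)+\nabla\phi'$ and $\langle\mu,\phi'\rangle=\alpha\OPT+\langle\mu,\phi\rangle$. So the left side equals $\alpha\langle x,c^*-\err\rangle+\langle Ax-\mu,\phi'\rangle$. Now apply~\eqref{eq:centered}, using $\|\nabla\phi'\|_x\le\|D\|_x+\alpha\langle x,c^*+\err\rangle$.
\end{proof}

\subsection{Counting steps}

In the rest of this section we consider any prefix of the run for which, until its last action began, $\gap\le M_0-1$ held and the capacity $m$ was not exhausted. Let $N$ be the number of arcs created plus the number of periods. Let $N_s$ be the number of steps, and let $b_i$ be the benefit of step $i$. Define the \EMPH{gain} and \EMPH{loss} as sums over drift steps,
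\[ \cG=\sum\alpha\langle x,c^*\rangle,\qquad\cL=\sum\alpha\langle x,\err\rangle, \]
and let $B=N\log n+\nu m$.

\begin{lemma}\label{lem:steps}
We have $\eps^2N_s+\cG+\gap=O(B+\cL)$ and $\sum_i\max\{b_i,0\}=O(B+\cL+N_s)$.
\end{lemma}
\begin{proof}
Every step has $\|D\|_x\le\eps$, and $|1/s_e-x_e|\le4\eps x_e$ throughout it. So it increases $\sum_e\ln s_e$ by at least $\langle x,D\rangle-4\eps^2$. Over its lifetime, an arc's $\ln s_e$ rises by at most $\ln(2M_2/\sigma)$. The initial gap is at most $1$. Therefore
\[ \textstyle\sum_ib_i\le O(N\log n)+4\eps^2N_s-\gap . \]
Suppose there are $N_d$ drift steps. By Lemma~\ref{lem:key},
\[ \textstyle\sum_ib_i\ge16\eps^2(N_s-N_d)+\cG/2-2\cL-\kappa\eps N_d . \]
Together these give $\eps^2N_s+\cG/2+\gap\le O(N\log n+\cL)+21\gamma\eps^2N_d$.

A capped step fills a charge or ends a period, so there are at most $N$ of them. Since $c^*-\err=c+\nabla\psi$, we have $\opt_w\le\langle x,c^*+\err\rangle/\eps$. Theorem~\ref{thm:drift} gives $N_d\le\Gamma(\cG+\cL)/\eps+\nu m+N$. Thus $21\gamma\eps^2N_d\le(\cG+\cL)/4+O(B)$, which proves the first bound, as $\gap\ge-1$. For the second, the negative benefits total at most $2\cL+\kappa\eps N_s$ in absolute value.
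\end{proof}

The loss on entry arcs is controlled by their charges. The loss on weighted arcs could be large if flow moved onto arcs that had large slack when the period began. The next proof shows that this happens only after a comparable amount of work.

\begin{lemma}\label{lem:loss}
We have $\cL=O(B)$.
\end{lemma}
\begin{proof}
The loss $\cL_{\rm entry}$ on entry arcs is their total charge, which is at most $N$.

Consider a drift step in a period that is not idle. Let $Z=\sum x_e\omega_e$, summed over the weighted arcs present, so the step loses $2\alpha Z/t_0$ on them. Let $D=(t-t_0)c+\nabla(y-y^0)$, with positive and negative parts $D^+$ and $D^-$. Every arc had nonnegative slack at time $t_0$. An entry arc created by a later split would have had nonnegative slack then as well. So $D_e\le s_e$ for all arcs, and $\omega_e\le s_e-D_e$ for weighted arcs.

Let $X$ count the steps and inspections in this period. An arc inspected during the period has $x_eD_e^+\le2$. The other arcs have kept their weights, and they contribute at most $\eps$ per step to $\|D\|_x$. So $\|D^+\|_x=O(X)$ and $Z\le O(X)+\|D^-\|_x$.

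Now apply Lemma~\ref{lem:key} to $D$. It gives
\[ (1-\kappa)\|D^-\|_x\le(1+\kappa)\|D^+\|_x+(\gap^0-\gap)+2\rho t_0\langle x,\err\rangle, \]
where $\gap^0$ is the gap at time $t_0$. A step lowers the gap by at most its benefit plus $\eps$. Weighted arcs contribute only $4\rho Z$ to the last term. Writing $Y$ for the sum of the positive benefits in the period, we obtain
\[ Z=O\Bigl(X+Y+\rho t_0\sum_{\text{entry arcs}}x_e\err_e\Bigr). \]

The values $\alpha/t_0$ sum to at most $\rho$ over the period. The whole run has at most $N+(\gamma+2)N_s$ inspections. Summing over periods and using Lemma~\ref{lem:steps},
\[ \cL\le N+O(\rho)\Bigl(N+\gamma N_s+\sum_i\max\{b_i,0\}+\cL_{\rm entry}\Bigr)\le N+O(\rho\gamma/\eps^2)(B+\cL). \]
The lemma follows from our choice of $\rho$.
\end{proof}

\subsection{Counting arcs}

\begin{lemma}\label{lem:arcs}
We have $N\le n^{1+o(1)}+\nu m$.
\end{lemma}
\begin{proof}
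By Lemma~\ref{lem:members}, there are $O(n\log n)$ memberships. Each is active for at most $\Pi$ periods, and every idle period but the last ends with an activation. A group lives for at most $\Pi$ periods. In each it gains $O(\log^2n)$ pieces per member from hub boundaries. A new track starts with $O(\log^2n)$ pieces per member. Every active member and every piece causes $\polylog n$ arcs per period, including those of Section~\ref{sec:create}. Hence
\[ N\le(\Pi\log n)^{O(1)}\,(n+\text{number of splits}). \]

Call a rail \EMPH{critical} in a period that is not idle if it is present at the start and $c_e^*>\sigma/(2nt_0)$. At a centered moment, Lemma~\ref{lem:key} with $\alpha=t$ and $\phi=y$ gives $t\langle x,c^*\rangle\le\poly(M_2)$, because $x$, $s$, $o$, and $t\cdot\err$ are all bounded by $\poly(M_2)$. As $x_e\ge1/M_2$, every rail then present has $tc_e^*\le\poly(M_2)$. Periods end at centered moments, so each rail is critical in $O(\Pi)$ periods.

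Let $\chi\le1/300$ be a parameter. For a piece $I=[z',z'']$, let $\tilde z=z'+(z''-z')/\chi$. Call a split of $I$ \EMPH{special} if $[z',\tilde z]$ overlaps a critical rail of the window or extends past the window's last station. Fix a group and a period. A split at least halves the length of a piece, so pieces that are split and whose lengths lie in one range $[2^i,2^{i+1})$ are disjoint. There are $O(\log n)$ such ranges. So each critical rail, and the window's end, causes $O(\chi^{-1}\log n)$ special splits. A rail lies in $O(\Pi\log^2n)$ windows at a time. In total there are $(\Pi\log n)^{O(1)}n/\chi$ special splits.

Now let $e$ be the entry arc of a piece whose split is not special. Its charge reached $1$ and $x_e\le1/\sigma$, so $\err_e\ge\sigma/(2t_0)$. The values $c^*$ of the rails overlapping $[z',\tilde z]$ therefore sum to at most $\err_e$. Since $\psi$ is $1$-Lipschitz, it follows that $\psi(\tilde z)\ge\psi(z')+(\tilde z-z')-\err_e$. By the definition of $\psi$ at the hub, some source $a$ of the group satisfies
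\begin{align*}
c_e^*&\ge\psi(a)+|az'|-\psi(z')\ \ge\ \psi(\tilde z)-|a\tilde z|+|az'|-\psi(z')\\
&\ge f_a(z')-f_a(\tilde z)-\err_e\ \ge\ \err_e/(300\chi),
\end{align*}
where the last inequality uses~\eqref{eq:slope}. While $e$ collected its charge of $1$, it contributed at least $1/(300\chi)$ to $\cG$. By Lemmas~\ref{lem:steps} and~\ref{lem:loss}, there are $O(\chi B)$ such splits.

Altogether, $N\le(\Pi\log n)^{O(1)}(n/\chi+\chi B)$. For a suitable $\chi=(\Pi\log n)^{-O(1)}$, this is at most $n^{1+o(1)}+(N+\nu m)/2$.
\end{proof}

\section{Recovering a transportation map from a flow}
\label{sec:recover}

The algorithm can stop only in the last period, when every remaining member has height $0$. All arcs are then straight. By Lemma~\ref{lem:invariants}, every optimal pair has a direct arc or a route of length exactly $|ab|$. So the network carries a flow of cost $\OPT$ that satisfies the supplies. The drift structure has halted, so $c=\nabla\phi$ for some $\phi$. Consequently \emph{every} flow that satisfies the supplies has the same cost $\langle\mu,\phi\rangle=\OPT$.

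We find an integral one by a maximum flow computation, which takes $m^{1+o(1)}$ time~\cite[Theorem 1.1]{BCK23}. Flow on a direct arc goes into the map $\tau$ unchanged. On each track, we scan the stations in order, keep a queue of the amounts that have entered by ramps, and serve each exiting ramp from the queue. By the triangle inequality, $\tau$ costs no more than the flow.

\begin{theorem}\label{thm:main}
For every constant $\delta>0$, there is a randomized algorithm with the following guarantee. Given $n$ points in the plane with real coordinates and spread $n^{O(1)}$, and integer supplies of total absolute value $n^{O(1)}$, it runs in $O(n^{1+\delta})$ time and with high probability returns an integral transportation map of minimum cost.
\end{theorem}
\begin{proof}
We condition on the success of the rotation, the choices of lines, and Theorem~\ref{thm:drift}. For every prefix considered in Section~\ref{sec:flow}, Lemma~\ref{lem:arcs} gives $B\le n^{1+o(1)}+2\nu m\log n$. By Lemmas~\ref{lem:steps} and~\ref{lem:loss}, $\gap=O(B)<M_0-1$. The number of steps, inspections, and nodes is
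\[ O(\gamma B/\eps^2)=n^{1+o(1)}+O(m/\log n)<m . \]
So the conditions on the prefix are restored after each action, and by induction they hold for the entire run. Hence the algorithm stops, and the map described above is optimal.

The drift structure takes $m^{1+2\delta}n^{o(1)}$ time, and everything else takes $mn^{o(1)}$ time. We abort if this bound is exceeded. Dividing $\delta$ by a constant proves the theorem.
\end{proof}

An integral map for supplies $\pm1$ is a perfect matching.

\begin{corollary}
For every constant $\delta>0$, a minimum cost Euclidean bipartite matching of $n$ points in the plane with spread $n^{O(1)}$ can be computed in $O(n^{1+\delta})$ time with high probability.
\end{corollary}

\section{Following real costs in general graphs}
\label{sec:drift}

We now prove Theorem~\ref{thm:drift}. Nothing in this section is geometric.

\subsection{Static representations}

The \EMPH{load} of an edge $f$ in a spanning forest $F$ is the total weight of the edges whose path in $F$ contains $f$. It is $0$ if $f\notin F$. The next lemma is a spanning tree version of Madry's construction~\cite{Mad10}, which builds on work of R\"acke~\cite{Rac08}.

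\begin{lemma}\label{lem:forest}
Given a weighted graph with $N\le m$ edges, we can sample in $Nn^{o(1)}$ time a maximal spanning forest $F$ with $\mathbb E[\load_F(f)]\le\gamma w_f$ for every edge $f$.
\end{lemma}
\begin{proof}
Assume the graph is connected. Let $j=\lceil N/2^{\sqrt{\log n}}\rceil$. Given multipliers $\pi_f>0$, we compute a tree $T$ of $\pi$-weighted average stretch $\gamma_0=O(\log^2n)$ for the lengths $\pi_f/w_f$~\cite{AN19}. Writing $l_f=\load_T(f)/w_f$, this means $\sum_f\pi_fl_f\le\gamma_0\sum_f\pi_f$.

Start with $\pi=1$ and repeat the following. Compute $T$, and let $l$ be the larger of $1$ and the $j$th largest $l_f$. Let $R=\{f:l_f>l\}$. Give $(T,R)$ mass $1/l$, and multiply each $\pi_f$ by $1+\min\{l_f,l\}/l$. Stop when the total mass reaches $1$.

The final sum of the multipliers is at most $Ne^{2\gamma_0}$. So for each $f$, the terms $\min\{l_f,l\}/l$ sum to $O(\gamma_0)$. Every iteration but the last doubles $j$ multipliers, so there are $n^{o(1)}$ iterations. We sample $(T,R)$ in proportion to mass. The expectation of $\load_T(f)$, counted only when $f\notin R$, is $O(\gamma_0)w_f$.

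Let $Y$ contain one arbitrary vertex, the endpoints of $R$, and the branching vertices of the subtree these span. Then $|Y|\le4j$, and the subtree consists of paths between vertices of $Y$. Remove an edge of least load from each path. The resulting forest $F_0$ avoids $R$ and has one root from $Y$ in each component.

If an edge $e$ has both ends in one component, let $\Phi(e)$ be the path between them. Otherwise let $\Phi(e)$ be the union of the paths from its ends to their roots. Consider the vertices that an edge $f\in F_0$ separates from their root. In $T$, they are left only by $f$ and at most one removed edge, whose load is no larger. So the edges $e$ with $f\in\Phi(e)$ have total weight at most $2\load_T(f)$.

Contract $F_0$ and apply the sampling of Bencz\'ur and Karger~\cite{BK15}. It preserves each edge's weight in expectation. With high probability it keeps $O(j\log n)$ edges and preserves all cuts within a factor of $2$. Recursively sample a tree $F_1$ of the result, with guarantee $\gamma_1$, and return $F=F_0\cup F_1$.

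Given $F_0$, an uncontracted edge $f$ has expected load at most $2\gamma_1w_f$. An edge $f\in F_0$ lies on the path of $e$ only if $f\in\Phi(e)$, or $f\in\Phi(e')$ for some $e'\in F_1$ on that path. So its expected load is at most $2(1+2\gamma_1)\load_T(f)$. The guarantee thus grows by a factor $O(\gamma_0)$ in each of $O(\sqrt{\log n})$ levels. Failures of the sparsifier add a negligible amount, because the weights are polynomially bounded.
\end{proof}

A \EMPH{representation} of $c$ is a vector $c+\nabla\phi$. For an integer $k$, let $\vartheta_k$ be the smallest value such that some representation has at most $k$ entries exceeding $\vartheta_k$ in absolute value.

\begin{lemma}\label{lem:represent}
In $Nn^{o(1)}$ time and with high probability, we can find a representation of norm at most $\gamma\,\opt_w$. We can also find a representation with at most $\gamma k$ entries exceeding $N\vartheta_k$ in absolute value, along with a set of at most $\gamma k$ arcs containing those entries.
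\end{lemma}
\begin{proof}
Take the representation that vanishes on a forest from Lemma~\ref{lem:forest}. Its entry at $e$ is the signed sum of the entries of \emph{any} representation around the fundamental cycle of $e$. Comparing with an optimal representation shows that its expected norm is $n^{o(1)}\opt_w$.

For the second claim, sample the forest with unit weights and compare with the representation defining $\vartheta_k$. In expectation, $n^{o(1)}k$ fundamental cycles contain one of its $k$ large entries. Every other cycle has sum at most $N\vartheta_k$ in absolute value.

In both cases we keep the best of $O(\log n)$ samples. In the second case, the best is the one whose $(\gamma k+1)$st largest entry is smallest.
\end{proof}

\subsection{The drift structure}

We use the dynamic tree cut sparsifier and the detection algorithm underlying Theorem~\ref{thm:cut}.

\begin{theorem}[{\cite[Sections 4 and 5.2]{BCK24}}]\label{thm:tree}
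Consider a graph of size $N=n^{\Theta(1)}$ undergoing $N$ edge updates. In $Nn^{o(1)}$ total time, a deterministic algorithm explicitly maintains a tree $T$ of hop diameter at most $\gamma$ whose nodes include the vertices and whose edges have weights $u$. For any two disjoint vertex sets, the minimum cut separating them in $T$ is between $1$ and $\gamma$ times that in the graph.

The algorithm also keeps a counter for each graph edge. An operation $\textsc{Add}(a,v)$ adds $v>0$ to the counters of a set of edges of total weight at most $\gamma u_a$ that includes every edge crossing the tree edge $a$. For a given threshold $\beta_0$, edge $e$ is reported and its counter reset when the counter would exceed $\beta_0/w_e$, and never before it reaches $\beta_0/(\gamma w_e)$. Each operation and report takes $n^{o(1)}$ amortized time.
\end{theorem}

Summing over level sets shows that $\|\nabla z\|_w\le\|\nabla z\|_u$ for every potential $z$ on $T$. Conversely, any potential on the vertices extends to $T$ with $\|\nabla z\|_u\le\gamma\|\nabla z\|_w$. To see this, extend each level set by the minimal minimum cut in $T$; these cuts are nested. We ignore tree edges lighter than every graph edge, since nothing crosses them. We also cap tree weights at an upper bound on the graph's total weight. This keeps all weights polynomially bounded.

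Let $r=m^\delta$. If $N\le r^2$, each step computes a representation $c'=c+\nabla\phi$ with $\|c'\|_w\le\gamma\,\opt_w$, moves by $\alpha c'$ with $\alpha=\min\{\bar\alpha,1/\|c'\|_w\}$, and examines every arc. It halts if $\alpha=\infty$. This satisfies Theorem~\ref{thm:drift} with $\Gamma=\gamma$. Otherwise, let $k=\lceil N/r\rceil$ and proceed recursively.

\paragraph{Phases and rounds.}
A \EMPH{phase} lasts for $k$ updates. At its start, we use the second part of Lemma~\ref{lem:represent} to mark at most $\gamma k$ arcs \EMPH{heavy}. Arcs inserted during the phase are also heavy. All other arcs are \EMPH{light}. One instance of Theorem~\ref{thm:tree} maintains a tree $T$ for the light arcs throughout. It receives $O(\gamma N)$ updates, so $T$ changes $Nn^{o(1)}$ times.

Each phase is divided into \EMPH{rounds}. A round ends with its phase, after $k'=\lfloor\nu k/(C\log n)\rfloor$ steps, or when $T$ is about to undergo more than $k$ changes since the round began. Here $C$ is a large constant. The number of rounds is at most some $R=rn^{o(1)}$.

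At the start of a round, we compute all potentials explicitly. We then find a representation of the costs on the light arcs alone whose norm $\Lambda$ is within a factor $\gamma$ of their optimum. Let $\phi$ be its potential, and let $c'=c+\nabla\phi$ on all arcs.

Let $T_0$ be the tree at the start of the round, rooted arbitrarily. We \EMPH{mark} its root, the endpoints of heavy arcs, all new tree nodes, the endpoints of tree edges that change, and all their ancestors in $T_0$. Unmarked nodes form unchanged pendant subtrees. A recursive drift structure, created anew in each round, stores the heavy arcs with costs $c'$ and the tree edges between marked nodes with cost $0$. All its weights are doubled. Its capacity is $N'=O(\gamma^2k)$, and we forward all changes to it.

We keep a potential $z$ on $T$, initially zero. At a marked node, $z$ changes as the recursive potential does. At an unmarked node, it equals $z$ at the lowest marked ancestor. A step calls the recursive step with cap $\min\{\bar\alpha,1/(2\Lambda)\}$ and obtains some $\alpha$. It implicitly adds $\alpha\phi$ and the change in $z$ to the potentials.

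Heavy arcs drift exactly as they do in the recursive structure. The light arcs move by at most $\alpha\Lambda$ plus the movement of the tree edges. So the total movement is at most $1$. If the recursive structure halts, then $\Lambda=0$ and $\opt_w=0$, and we halt too.

\begin{lemma}
The number of uncapped steps is at most $O(\gamma^2\Gamma')\sum\alpha\cdot\opt_w+\nu N$, where $\Gamma'$ is the factor for the recursive structure and its additive parameter is $\nu'=\nu N/(2RN')$.
\end{lemma}
\begin{proof}
By extending an optimal potential to $T$, we see that the optimum of the recursive instance is at most $2\gamma(\opt_w+\Lambda)$. An uncapped step is either uncapped in the recursive structure or has $\alpha=1/(2\Lambda)$. Call a round \EMPH{good} if $\Lambda\le2\gamma\,\opt_w$ at each of its steps. A good round has at most $O(\gamma^2\Gamma')\sum\alpha\cdot\opt_w+\nu'N'$ uncapped steps. The additive terms total at most $\nu N/2$.

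We claim that each phase has $O(\log n)$ rounds that are not good. Let $\opt_{\rm light}$ be the optimum for the light arcs alone. It is at most $\opt_w$, and it never increases during a phase. Let $\vartheta$ be the value of $\vartheta_k$ at the start of the phase. By the choice of heavy arcs, $\opt_{\rm light}\le n^{O(1)}\vartheta$. At most $k$ arcs are deleted in the phase, so $\opt_w\ge n^{-O(1)}\vartheta$ throughout.

In a round that is not good, $\opt_w$ at some step is less than half the value $\opt_{\rm light}$ had when the round began. So $\opt_{\rm light}$ began the round above $n^{-O(1)}\vartheta$ and fell by more than half during it. This proves the claim. There are $O(r)$ phases, so these rounds contain $O(rk'\log n)\le\nu N/2$ steps.
\end{proof}

\paragraph{Reporting.}
Arcs raise \EMPH{alarms}. At the end of each step, we check every arc with a pending alarm and report it if $w_e|p_e-\hat p_e|\ge\beta/2$. It suffices to ensure that an arc raises an alarm whenever it has drifted by more than $\beta/(2w_e)$ since its last check.

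All arcs raise an alarm when a round starts. The recursive structure uses $\beta'=\beta/(16\gamma)$, and a heavy arc raises an alarm when that structure reports it. A light arc drifts for two reasons. The first is its constant velocity $c'_e$. A priority queue raises an alarm when this has contributed $\beta/(4w_e)$ since the last check. The second is the change in $\nabla z$ along its path in $T$.

To \EMPH{flush} a tree edge $a$, we call $\textsc{Add}(a,v)$, where $v$ is the absolute change in $(\nabla z)_a$ since its last flush in the round. We flush $a$ whenever the recursive structure reports it, so its unflushed change is at most $\beta'/u_a$. We also flush it just before it is deleted or its cut changes. A second copy of the deterministic tree algorithm, run one update ahead, tells us which tree edges are about to be inserted or deleted. Only edges on the paths between their endpoints can have their cuts changed. There are $O(\gamma)$ such edges per change, and dynamic trees~\cite{ST83} list them.

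We use the threshold $\beta_0=\beta/8$, and a light arc raises an alarm when the tree algorithm reports it. Suppose it has not done so since its last check. The flushed changes along its path then total at most $\beta/(8w_e)$. Its path has at most $\gamma$ edges, each of weight at least $w_e$. So the unflushed changes at the last check and at present total at most $2\gamma\beta'/w_e=\beta/(8w_e)$. The arc has drifted by at most $\beta/(2w_e)$ in all, as required.

The sum of $u_av$ over all flushes is at most the number of steps. So apart from those at the starts of rounds, there are $Nn^{o(1)}$ alarms.

\begin{proof}[Proof of Theorem~\ref{thm:drift}]
Capacity shrinks by a factor $r/n^{o(1)}$ per level, so the recursion has depth $O(1/\delta)$. Hence $\Gamma=\gamma^{O(1/\delta)}$, independently of $\beta$ and $\nu$. At every level, $1/\beta$, $1/\nu$, and the query time remain $n^{o(1)}$. By induction, a round takes $Nn^{o(1)}+N'r^2n^{o(1)}=Nrn^{o(1)}$ time, so all rounds take $Nr^2n^{o(1)}$ time.

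Randomness is used only in Lemma~\ref{lem:represent}, and each call uses fresh random bits. By a union bound, all calls succeed with high probability, even though the operations are chosen adaptively.
\end{proof}

\end{document}
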